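\documentclass{article}
\usepackage{amssymb,amsmath,amsfonts,amsthm,times}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\fL}{\mathfrak{L}}
\newcommand{\pf}{\noindent\textit{Proof:} }
\newcommand{\epf}{\hfill$\square$\bigskip}

\begin{document}

\title{The Discrete Spectrum of Planar Schr\"odinger Operators\\ and a Converse to Courant's Inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that in two dimensions the number $N$ of bound states of a Schr\"odinger operator is determined, up to a universal factor, by the largest number $P$ of separated regions each of which binds on its own. On $\Z^2$, and on every planar graph, $P\le N\le 6P-2$. On planar domains, $P\le N\le 3P-2$. The potential is arbitrary, with no condition on its sign or decay, and all three terms refer to the same coupling constant and the same energy. Equivalently, the energy $\fL_k$ of a spectral minimal $k$--partition of a planar domain obeys $\lambda_k\le\fL_k\le\lambda_{3k-4}$ for $k\ge2$. Thus Faber--Krahn and Cheeger inequalities for the lowest eigenvalue extend to all eigenvalues. The proof is topological. On $\Z^d$ with $d\ge3$ the statement is false: $N$ can be arbitrarily large while $P\le2$.
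\end{abstract}

\section{Introduction}\label{sec-1}

For a potential $V\ge0$ on $\R^d$, $d\ge3$, the Cwikel--Lieb--Rozenblum inequality bounds the number of negative eigenvalues of $-\Delta-V$ by a multiple of the phase space volume of $\{p^2<V(x)\}$. By Weyl's law this bound has the right order at large coupling. Bach, de Siqueira Pedra and Lakaev \cite{BPL} asked whether this semi-classical quantity controls the number of bound states on $\Z^d$ from both sides. They found that in general it does not. No multiple of it is a lower bound if $d\ge3$, and no multiple of it is an upper bound if $d\le2$. They single out the case $d=2$ as especially hard. Upper bounds in terms of weighted norms of $V$ are known there, both on the lattice \cite{BPL,MV,RS} and in the continuum \cite{Sol,Sha,GN,FL}, but they cannot be reversed for general potentials.

The purpose of this paper is to exhibit a quantity which, in two dimensions, is comparable to the number of bound states for \emph{every} real potential.

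Let $\Gamma$ be the vertex set of a locally finite graph with edge weights $c_{xy}>0$, and let $V:\Gamma\to\R$. For real, finitely supported $u$ we set
\begin{equation}\label{eq-q}
q[u]\ \doteq\ \sum_{\text{edges }\{x,y\}}c_{xy}\,\big(u(x)-u(y)\big)^2-\sum_{x\in\Gamma}V(x)\,u(x)^2 .
\end{equation}
For $\Gamma=\Z^d$ we take $c_{xy}=1$, so that $q$ is the form of $-\Delta-V$. We denote by $N[V]\in\mathbb N_0\cup\{\infty\}$ the supremum of the dimensions of the subspaces on which $q$ is negative definite. For a decaying potential on $\Z^d$, this is the number of negative eigenvalues of $-\Delta-V$, counting multiplicities.

A finite set $S\subseteq\Gamma$ is called \textit{binding} if it supports a function $u$ with $q[u]<0$, that is, if its lowest Dirichlet eigenvalue is negative. Two sets are \textit{separated} if they are disjoint and no edge joins them. We define the \textit{packing number}
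\begin{equation}\label{eq-P}
P[V]\ \doteq\ \sup\big\{k\;\big|\ \text{there are $k$ pairwise separated binding sets}\big\}.
\end{equation}
We write $P'[V]$ for the same supremum taken over pairwise disjoint binding sets. Functions on separated sets are orthogonal with respect to $q$, and hence
\begin{equation}\label{eq-easy}
P[V]\ \le\ N[V].
\end{equation}
This is the inequality behind Courant's nodal domain theorem. Our main result is that in the plane it can be reversed.

\subsection{Two-Sided Bounds on the Lattice}\label{subsec-1.1}

\begin{theorem}[Two-sided bound, planar graphs]\label{thm-1.1}
Let $\Gamma=\Z^2$, or let $\Gamma$ be any locally finite planar graph with arbitrary positive edge weights. Then, for every $V:\Gamma\to\R$ with $N[V]\neq0$,
\begin{equation}\label{eq-main1}
P[V]\ \le\ N[V]\ \le\ 6\,P[V]-2,\qquad\text{and}\qquad N[V]\ \le\ 3\,P'[V]-2 .
\end{equation}
\end{theorem}

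The essential point is that the \emph{same} potential appears on both sides. Replacing $V$ by $V+E$, we see that the number of eigenvalues below any energy $E$ is determined, within a factor of $6$, by ground state energies of subsets compared with this very $E$. On $\Z^2$, conjugation by $(-1)^{x_1+x_2}$ turns the eigenvalues above the band $[0,8]$ into the negative eigenvalues of $-\Delta+V$. So for every decaying real $V$ the size of the whole discrete spectrum lies between $P[V]+P[-V]$ and six times this number.

Nothing of this kind holds in higher dimensions.

\begin{theorem}[Failure for $d\ge3$]\label{thm-1.2}
Let $d\ge3$ and $n\ge3$. There is a finitely supported $V:\Z^d\to\R$ with $N[V]\ge n$ and $P[V]\le2$.
\end{theorem}

\subsection{Two-Sided Bounds in the Continuum}\label{subsec-1.2}

Let $X\subseteq\R^2$ be either an open set or the closure of a bounded Lipschitz domain. Let $a$ be a locally bounded, measurable field of non-negative symmetric $2\times2$ matrices on $X$, and let $V$ be a real Radon measure on $X$. On the space $\mathcal D$ of real Lipschitz functions with compact support in $X$ we consider
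\begin{equation}\label{eq-qc}
q[u]\ \doteq\ \int_X\nabla u\cdot a\,\nabla u\;\mathrm d^2x-\int_X u^2\,\mathrm dV .
\end{equation}
This covers Dirichlet, Neumann and Robin conditions. It also covers smooth metrics on the sphere, since a point has capacity zero. Let $N^{cont}[V]$ be the supremum of the dimensions of the subspaces of $\mathcal D$ on which $q$ is negative definite. When $q$ is semi-bounded and closable, this is the dimension of the negative spectral subspace of the corresponding operator. A relatively open set $U\subseteq X$ is \textit{binding} if it contains the support of some $u\in\mathcal D$ with $q[u]<0$. Let $P^{cont}[V]$ be the supremum of the numbers of pairwise disjoint binding sets.

\begin{theorem}[Two-sided bound, planar domains]\label{thm-1.3}
If $N^{cont}[V]\ne0$, then
\begin{equation}\label{eq-main2}
P^{cont}[V]\ \le\ N^{cont}[V]\ \le\ 3\,P^{cont}[V]-2 .
\end{equation}
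\end{theorem}

Now fix a positive Radon measure $\mu$ on $X$ with full support, and let $\lambda_1\le\lambda_2\le\cdots$ be the min-max values of $q[u]/\int u^2\,\mathrm d\mu$. Let $\lambda_1(U)$ be the infimum of this quotient over the functions supported in $U$. The energy of a \textit{spectral minimal $k$--partition} \cite{HHT} is
\begin{equation*}
\fL_k\ \doteq\ \inf\Big\{\max_{1\le i\le k}\lambda_1(U_i)\;\Big|\ U_1,\dots,U_k\subseteq X\text{ disjoint and relatively open}\Big\}.
\end{equation*}

\begin{corollary}[Converse to Courant's inequality]\label{cor-1.4}
For all $k\ge2$,
\begin{equation}\label{eq-courant}
\lambda_k\ \le\ \fL_k\ \le\ \lambda_{3k-4}.
\end{equation}
\end{corollary}

For $k=2$ this is the familiar identity $\fL_2=\lambda_2$. For the Dirichlet Laplacian of a smooth bounded domain one has $\fL_k<\fL_{k+1}$ \cite{HHT}, and then \eqref{eq-courant} gives $\lambda_k<\lambda_{3k-1}$. This is the bound $2k-1$ on the multiplicity of $\lambda_k$, due to Cheng \cite{Cheng} for $k=2$ and to Nadirashvili \cite{Nad} in general. Corollary~\ref{cor-1.4} is a stable form of that bound. It also controls eigenvalues that are merely close, and it needs no unique continuation.

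Any lower bound on ground state energies now yields a lower bound on all eigenvalues. We give two examples. Here $j_0=2.4048\ldots$ is the first zero of the Bessel function $J_0$.

\begin{corollary}[Higher Faber--Krahn and Cheeger inequalities]\label{cor-1.5}\hfill
\begin{enumerate}
\item[(i)] The Dirichlet eigenvalues of an open set $\Omega\subset\R^2$ of finite area obey
\begin{equation}\label{eq-FK}
\lambda_n(\Omega)\,|\Omega|\ \ge\ \pi j_0^2\,\Big\lceil\frac{n+2}{3}\Big\rceil,\qquad n\ge1 .
\end{equation}
\item[(ii)] Let $0=\lambda_1\le\lambda_2\le\cdots$ be the eigenvalues of the normalized Laplacian of a finite, connected, weighted planar graph with at least $3k-4$ vertices, where $k\ge2$. Then there are $k$ disjoint non-empty sets of vertices, each of conductance at most $\sqrt{2\lambda_{3k-4}}$.
\end{enumerate}
\end{corollary}

For $5\le n\le53$, inequality \eqref{eq-FK} is stronger than both the Krahn--Szeg\H{o} bound $2\pi j_0^2$ and the Berezin--Li--Yau bound $2\pi n$ \cite{Ber,LY}.

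The constants in our main theorems cannot be improved by much.

\begin{proposition}[Saturation]\label{prop-1.6}
The upper bound in \eqref{eq-main2} is attained with $P^{cont}=2$, and the bound $6P-2$ in \eqref{eq-main1} is attained by a planar graph with $P=1$. For every $m\in\mathbb N$ there is an example with $N^{cont}=9m$ and $P^{cont}\le4m$.
\end{proposition}

We do not know the best asymptotic factor in \eqref{eq-main2}; it lies in $[9/4,3]$. Any value below $j_0^2/2=2.89\ldots$ would improve the Berezin--Li--Yau bound for all large $n$.

The idea of counting bound states by packing goes back to Fefferman and Phong \cite{Fef}; see also \cite{KS,GNY} and the landscape law \cite{DFM,AFMWZ}. Equality of eigenvalues and partition energies on trees was shown by Miclo \cite{Mic}. The closest result to ours is that of Lee, Oveis Gharan and Trevisan \cite{LGT}. For the Laplacian of a planar graph they find $k$ disjointly supported functions with Rayleigh quotients at most $C\lambda_{2k}$, which gives Corollary~\ref{cor-1.5}(ii) with the bound $C\sqrt{\lambda_{2k}}$.

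The two-sided estimates in \cite{Fef,KS,DFM,AFMWZ,LGT} rescale the coupling constant or the energy, and they assume a sign condition. Such a rescaling can change the number of bound states without limit. For instance, $V=(2|x|\ln|x|)^{-2}\,\mathbf 1[|x|>2]$ has finitely many bound states in $\R^2$, whereas $(1+\varepsilon)V$ has infinitely many for each $\varepsilon>0$. As far as we know, no upper bound on $N$ in terms of $P$ at the same coupling was available in the plane.

Our proof uses no cut-off functions, and this is why nothing is lost in the coupling. Every function of negative energy has a binding nodal domain. We use these domains to construct an odd map from the unit sphere of the negative subspace to a space of signed measures with few atoms, and we bound the cohomological dimension of that space. Arguments of Borsuk--Ulam type were applied to nodal sets by S\'evennec \cite{Sev}, Otal and Rosas \cite{OR}, and Lov\'asz and Schrijver \cite{LS}. Spaces of measures with boundedly many atoms are the barycenter spaces of Bahri and Coron \cite{BC}; see also \cite{KK}. Our count of dimensions is modelled on the cell decomposition of Fox and Neuwirth \cite{FN}.

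The proofs are located as follows.

\begin{center}
\begin{tabular}{|l|c|l|}
\hline
Theorem~\ref{thm-1.1} & $\to$ & Section~\ref{subsec-3.1}, from Theorem~\ref{thm-2.1}\\ \hline
Theorem~\ref{thm-1.3} & $\to$ & Section~\ref{subsec-3.2}, from Theorem~\ref{thm-2.1}\\ \hline
Corollaries~\ref{cor-1.4} and \ref{cor-1.5} & $\to$ & Section~\ref{subsec-3.3}\\ \hline
Proposition~\ref{prop-1.6} & $\to$ & Section~\ref{subsec-3.4}\\ \hline
Theorem~\ref{thm-1.2} & $\to$ & Section~\ref{sec-4}\\ \hline
\end{tabular}
\end{center}

Two topological lemmas are proven in the appendix.

\section{A Covering Theorem for Planar Sets}\label{sec-2}

By a \textit{polyhedron} we mean a finite union of points, closed segments and closed triangles in $\R^2$. Both main theorems follow from the next statement.

\begin{theorem}[Covering theorem]\label{thm-2.1}
Let $(O_i)_{i\in I}$ be a finite family of open subsets of the sphere $S^{n-1}$ such that the sets $O_i$ and $-O_i$ together cover $S^{n-1}$. Call a pair $(J,J')$ of subsets of $I$, not both empty, \emph{admissible} if
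\begin{equation*}
\bigcap_{i\in J}O_i\ \cap\ \bigcap_{i\in J'}(-O_i)\ \neq\ \varnothing .
\end{equation*}
Let a polyhedron $A(J)$ be given for every $J\subseteq I$, increasing with $J$ and empty exactly when $J$ is empty. Assume that, for every admissible pair, $A(J)$ and $A(J')$ are disjoint and their union has at most $k$ connected components. Then
\begin{equation*}
n\ \le\ 3k-2 .
\end{equation*}
\end{theorem}

We would like to represent each component by a point which moves continuously as components grow and merge. This cannot be done inside the plane, because a component may close up to a ring around another one. It can be done after adding one dimension.

\subsection{Lifting Planar Sets}\label{subsec-2.1}

Let $L$ be a non-empty connected polyhedron. Its \textit{holes} are the bounded components of $\R^2\setminus L$. Let $L^f$ be the union of $L$ and its holes. Writing $|\cdot|$ for area, we define the \textit{lift} of $L$ by
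\begin{equation}\label{eq-lift}
\widehat L\ \doteq\ \Big(L\times\big[0,|L^f|\big]\Big)\ \cup\bigcup_{D\text{ hole of }L}\Big(\overline D\times\big[|D|,|L^f|\big]\Big)\ \subset\ \R^3 .
\end{equation}
Thus every hole is roofed over, at a height given by its area. The following lemma is proven in Appendix~\ref{subsec-A.1}. It is the only place in this section where planarity of the sets $A(J)$ enters.

\begin{lemma}\label{lem-2.2}
Let $L,L'$ be non-empty connected polyhedra.
\begin{enumerate}
\item[(i)] $\widehat L$ is compact and contractible.
\item[(ii)] If $L\subseteq L'$, then $\widehat L\subseteq\widehat{L'}$.
\item[(iii)] If $L\cap L'=\varnothing$, then $\widehat L\cap\widehat{L'}=\varnothing$.
\end{enumerate}
\end{lemma}

\subsection{Signed Measures with Few Atoms}\label{subsec-2.2}

Fix $k\in\mathbb N$ and $R,\varepsilon>0$, and set $Q\doteq[-R,R]^2\times[0,R]$. Let $Z$ be the set of probability measures on $Q\times\{+,-\}$ with the following two properties:
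\begin{itemize}
\item the support consists of at most $k$ points, called \textit{atoms};
\item if $(p,+)$ and $(p',-)$ are atoms, then $|p-p'|_\infty\ge\varepsilon$.
\end{itemize}
Both conditions are preserved under weak limits, so $Z$ is compact and metrizable in the weak topology. Exchanging $+$ and $-$ is an involution of $Z$, and it has no fixed points by the second condition. We denote the quotient by $Z/\pm$.

\begin{lemma}\label{lem-2.3}
The \v Cech cohomology $H^m(Z/\pm\,;\mathbb F_2)$ vanishes for $m>3k-3$.
\end{lemma}

The proof is given in Appendix~\ref{subsec-A.2}. Roughly speaking, each atom contributes its mass and two horizontal coordinates, while its height varies in a convex set and contributes nothing. The total mass and a common horizontal translation remove three parameters.

\subsection{Proof of Theorem \ref{thm-2.1}}\label{subsec-2.3}

\noindent\textit{Step 1: The nerve.} The admissible pairs $\sigma=(J,J')$ are the simplices of a finite simplicial complex $\mathcal N$, whose vertices form a subset of $I\times\{+,-\}$. The map $\sigma\mapsto-\sigma\doteq(J',J)$ is a simplicial involution. Since $A(J)\cap A(J')=\varnothing$, we have $J\cap J'=\varnothing$. Hence $\sigma$ and $-\sigma$ have no vertex in common. In particular, no $O_i$ is the whole sphere.

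To $t\in S^{n-1}$ we assign the point of $\mathcal N$ whose barycentric coordinate at $(i,\pm)$ is proportional to $\mathrm{dist}(\pm t,S^{n-1}\setminus O_i)$. This defines a continuous map $g:S^{n-1}\to\mathcal N$ which is odd, meaning that it commutes with the involutions.

\medskip\noindent\textit{Step 2: Contractible carriers.} For $\sigma=(J,J')$ we set
\begin{equation*}
X_\sigma\ \doteq\ \bigcup_{L}\big(\widehat L\times\{+\}\big)\ \cup\ \bigcup_{L'}\big(\widehat{L'}\times\{-\}\big),
\end{equation*}
where $L$ and $L'$ run over the components of $A(J)$ and of $A(J')$, respectively. By Lemma~\ref{lem-2.2}, these lifts are pairwise disjoint, compact and contractible, and there are at most $k$ of them. Moreover, $X_\tau\subseteq X_\sigma$ whenever $\tau$ is a face of $\sigma$.

As $\mathcal N$ is finite, we can choose $R$ and $\varepsilon$ such that all lifts lie in $Q$ and, for each $\sigma$, lifts of opposite signs have distance at least $\varepsilon$ in the maximum norm. Then
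\begin{equation*}
B_\sigma\ \doteq\ \big\{\text{probability measures supported on at most $k$ points of }X_\sigma\big\}
\end{equation*}
is a subset of $Z$. It increases with $\sigma$, and the involution of $Z$ maps $B_\sigma$ onto $B_{-\sigma}$.

We claim that $B_\sigma$ is contractible. Choose a homotopy $\phi_s:X_\sigma\to X_\sigma$ from the identity to a map which collapses each lift to one of its points. Pushing measures forward by $\phi_s$ is jointly continuous and does not increase the number of atoms. It deforms $B_\sigma$, within itself, into the set of all probability measures on a fixed set of at most $k$ points. That set is convex and contained in $B_\sigma$, which proves the claim.

\medskip\noindent\textit{Step 3: An odd map into $Z$.} We construct a continuous odd map $f:\mathcal N\to Z$ with $f(\sigma)\subseteq B_\sigma$, by induction on the dimension of $\sigma$. From each pair $\{\sigma,-\sigma\}$ choose one simplex $\sigma$. If it is a vertex, map it to any point of $B_\sigma$. Otherwise $f$ is already defined on $\partial\sigma$, with values in $B_\sigma$, and it extends to $\sigma$ because $B_\sigma$ is contractible. On $-\sigma$ we define $f$ by oddness.

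\medskip\noindent\textit{Step 4: Conclusion.} Let $w\in H^1(Z/\pm\,;\mathbb F_2)$ be the characteristic class of the double cover $Z\to Z/\pm$. The odd map $f\circ g$ induces a map $\R\mathrm P^{n-1}\to Z/\pm$ which pulls $w$ back to the class of the cover $S^{n-1}\to\R\mathrm P^{n-1}$. The $(n-1)$--th power of the latter class is non-zero. Hence $w^{n-1}\ne0$, and Lemma~\ref{lem-2.3} gives $n-1\le3k-3$. \epf

\section{Derivation of the Two-Sided Bounds}\label{sec-3}

\subsection{Planar Graphs}\label{subsec-3.1}

\begin{lemma}\label{lem-3.1}
Let $q$ be given by \eqref{eq-q}. If $q[u]<0$, then there is a connected binding set on which $u>0$, or one on which $u<0$.
\end{lemma}

\pf Let $S_1,\dots,S_m$ be the connected components of $\{u>0\}$ and of $\{u<0\}$, and set $u_j\doteq u\mathbf 1_{S_j}$. Then
\begin{equation*}
q[u]\ =\ \sum_{j=1}^m q[u_j]-2\sum c_{xy}\,u(x)u(y),
\end{equation*}
where the last sum runs over the edges joining two different sets $S_j$. On each such edge $u(x)u(y)<0$. Hence $\sum_jq[u_j]\le q[u]<0$, and some $S_j$ is binding. \epf

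\noindent\textbf{Proof of Theorem~\ref{thm-1.1}:} In view of \eqref{eq-easy}, only the upper bounds need a proof. Let $E$ be a subspace of finite dimension $n\ge1$ on which $q$ is negative definite, and identify its unit sphere with $S^{n-1}$. All functions in $E$ are supported in one finite set $\Lambda$. Draw the subgraph induced on $\Lambda$ in the plane, without crossings and with polygonal edges.

Let $I$ be the family of connected binding subsets of $\Lambda$. For $S\in I$ we set
\begin{equation*}
O_S\ \doteq\ \{u\in S^{n-1}\;|\ u>0\text{ on }S\}.
\end{equation*}
By Lemma~\ref{lem-3.1}, the open sets $\pm O_S$ cover the sphere. For $J\subseteq I$, let $A(J)$ be the drawing of the subgraph induced on $\bigcup_{S\in J}S$.

If $(J,J')$ is admissible, some $u$ is positive at all vertices of $A(J)$ and negative at all vertices of $A(J')$. These two polyhedra are therefore disjoint. The vertex set of each of their components contains a member of $I$, so it is binding. Thus there are at most $P'[V]$ components in total. Since the subgraphs are induced, different components of $A(J)$ are separated. So $A(J)$ has at most $P[V]$ components, and the same holds for $A(J')$. Theorem~\ref{thm-2.1} yields
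\begin{equation*}
n\ \le\ 3\min\{2P[V],\,P'[V]\}-2 ,
\end{equation*}
and we take the supremum over $E$. \epf

\subsection{Planar Domains}\label{subsec-3.2}

\begin{lemma}\label{lem-3.2}
Let $q$ be given by \eqref{eq-qc}, and let $u\in\mathcal D$ with $q[u]<0$. Then there is a compact connected set $K\subseteq X$ on which $u$ has no zero and which contains the support of some $v\in\mathcal D$ with $q[v]<0$.
\end{lemma}

\pf For $\delta>0$ let $u_\delta\doteq\mathrm{sgn}(u)\,(|u|-\delta)_+\in\mathcal D$. Almost everywhere, $\nabla u_\delta=\mathbf 1[|u|>\delta]\,\nabla u$, and $\nabla u=0$ on $\{u=0\}$. By dominated convergence, $q[u_\delta]\to q[u]$ as $\delta\searrow0$. Fix $\delta$ with $q[u_\delta]<0$.

Since $X$ is locally connected, the components of $\{|u|>\delta/2\}$ are relatively open. Hence only finitely many of them, say $U_1,\dots,U_m$, meet the compact set $\{|u|\ge\delta\}$. The sets $U_j\cap\{|u|\ge\delta\}$ are compact and pairwise disjoint. It follows that $v_j\doteq u_\delta\mathbf 1_{U_j}$ belongs to $\mathcal D$ and that $\sum_jq[v_j]=q[u_\delta]<0$. Choose $j$ with $q[v_j]<0$. The closure $K$ of $U_j$ is compact and connected, and $|u|\ge\delta/2$ on $K$. \epf

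\noindent\textbf{Proof of Theorem~\ref{thm-1.3}:} The lower bound holds because functions with disjoint supports are orthogonal with respect to $q$.

For the upper bound, let $E\subseteq\mathcal D$ be a subspace of finite dimension $n\ge1$ on which $q$ is negative definite. By Lemma~\ref{lem-3.2} and the compactness of the unit sphere $S^{n-1}$ of $E$, there are finitely many compact connected sets $K_i$, $i\in I$, with two properties. Each $K_i$ contains the support of a function of negative energy. The open sets
\begin{equation*}
O_i\ \doteq\ \{u\in S^{n-1}\;|\ u>0\text{ on }K_i\},
\end{equation*}
together with the sets $-O_i$, cover the sphere.

Let $K_i'$ be the union of those closed squares of a fine grid which meet $K_i$. It is a connected polyhedron. We choose the grid so fine that $K_i'\cap K_j'=\varnothing$ whenever $K_i\cap K_j=\varnothing$, and we set $A(J)\doteq\bigcup_{i\in J}K_i'$.

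Let $(J,J')$ be admissible. For $i\in J$ and $j\in J'$, some $u$ is positive on $K_i$ and negative on $K_j$, so these sets are disjoint. Hence $A(J)\cap A(J')=\varnothing$. Every component of $A(J)\cup A(J')$ contains some $K_i$. Disjoint neighborhoods of the components, intersected with $X$, are therefore binding, and there are at most $P^{cont}[V]$ components. Theorem~\ref{thm-2.1} gives $n\le3P^{cont}[V]-2$. \epf

\subsection{Bounds on Individual Eigenvalues}\label{subsec-3.3}

\noindent\textbf{Proof of Corollary~\ref{cor-1.4}:} The first inequality is the min-max principle. If $\lambda>\lambda_n$, then $N^{cont}[V+\lambda\mu]\ge n$. By Theorem~\ref{thm-1.3}, there are $\lceil(n+2)/3\rceil$ disjoint sets $U_i$ with $\lambda_1(U_i)<\lambda$. Hence
\begin{equation}\label{eq-ceil}
\fL_{\lceil(n+2)/3\rceil}\ \le\ \lambda_n .
\end{equation}
For $n=3k-4$ the index on the left equals $k$. \epf

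\noindent\textbf{Proof of Corollary~\ref{cor-1.5}:} (i) Among $k$ disjoint open subsets of $\Omega$, one has area at most $|\Omega|/k$. The Faber--Krahn inequality $\lambda_1(U)\,|U|\ge\pi j_0^2$ thus gives $\fL_k\ge\pi j_0^2\,k/|\Omega|$. Now use \eqref{eq-ceil}.

(ii) Let $\mu(x)\doteq\sum_yc_{xy}$. The conductance of a set $S$ is $\mu(S)^{-1}\sum_{x\in S,\,y\notin S}c_{xy}$. We apply Theorem~\ref{thm-1.1} to $V=\lambda\mu$ with $\lambda>\lambda_{3k-4}$ and obtain $P'[V]\ge k$. So there are $k$ disjointly supported functions with Rayleigh quotients below $\lambda$. By the standard proof of Cheeger's inequality (see \cite{LGT}), the support of each of them contains a non-empty set of conductance at most $\sqrt{2\lambda}$. As the graph is finite, we may let $\lambda\searrow\lambda_{3k-4}$. \epf

\subsection{Saturation of the Bounds}\label{subsec-3.4}

\noindent\textbf{Proof of Proposition~\ref{prop-1.6}:} On the complete graph with four vertices and unit weights, the constant potential $V=5$ has $N[V]=4$ and $P[V]=1$.

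Next let $X=\R^2$, let $a$ be the identity, and let $V=\lambda\mu$, where $\mu$ is the area measure of the unit sphere in stereographic coordinates. Then $N^{cont}[V]$ is the number of eigenvalues of the sphere below $\lambda$. Recall that, among subsets of the sphere of given area, caps have the lowest Dirichlet eigenvalue \cite{Spe}.

A cap of area $4\pi/3$ is smaller than a hemisphere, so its eigenvalue exceeds $2$. For $\lambda$ slightly above $2$ we therefore have $N^{cont}=4$ and $P^{cont}\le2$, which is equality in \eqref{eq-main2}.

The cap $\{\cos\vartheta>3/5\}$ has area $4\pi/5$. It is smaller than the nodal domain $\{\cos\vartheta>1/\sqrt3\}$ of the spherical harmonic $3\cos^2\vartheta-1$, so its eigenvalue exceeds $6$. For $\lambda$ slightly above $6$ we obtain $N^{cont}=9$ and $P^{cont}\le4$. This remains true if $\R^2$ is replaced by a large disc. A union of $m$ disjoint translates of that disc gives the last assertion. \epf

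\section{Three and More Dimensions}\label{sec-4}

In three dimensions there is room for a complete graph. Colin de Verdi\`ere \cite{CdV} used this to produce eigenvalues of high multiplicity, and we adapt his idea to the lattice.

\medskip\noindent\textbf{Proof of Theorem~\ref{thm-1.2}:} We regard $\Z^3$ as a subset of $\Z^d$. For $1\le i\le n$ we set $t_i\doteq(2i,2i,1)$ and
\begin{equation*}
T_i\ \doteq\ \{(x,2i,0)\,|\,2\le x\le2n\}\ \cup\ \{t_i\}\ \cup\ \{(2i,y,2)\,|\,2\le y\le2n\}.
\end{equation*}
These sets are connected and pairwise separated. For $i<j$ let $e_{ij}=e_{ji}\doteq(2j,2i,1)$. Let $\Lambda$ consist of all the sets $T_i$ and all the points $e_{ij}$. Each $e_{ij}$ has exactly two neighbors in $\Lambda$, one in $T_i$ and one in $T_j$.

For $\eta>0$, let $\psi$ be equal to $1$ on the sets $T_i$, to $\eta$ at the points $e_{ij}$, and to $0$ outside $\Lambda$. With $\kappa\doteq\frac n2+\frac14$, we define
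\begin{equation*}
V\ \doteq\ \frac{-\Delta\psi}{\psi}+\eta\,\kappa\,\mathbf 1_{\{t_1,\dots,t_n\}}\qquad\text{on }\Lambda .
\end{equation*}
For $f:\Lambda\to\R$, the ground state representation gives $\eta^{-1}q[\psi f]=\eta^{-1}D[f]+b[f]$. Here $D[f]$ is the sum of $(f(x)-f(y))^2$ over the edges inside the sets $T_i$, and
\begin{equation*}
b[f]\ \doteq\ \sum_{i<j}\ \sum_{y\in\Lambda,\ y\sim e_{ij}}\big(f(e_{ij})-f(y)\big)^2-\kappa\sum_{i}f(t_i)^2 .
\end{equation*}
If $f$ takes a constant value $f_i$ on each $T_i$ and $f(e_{ij})=(f_i+f_j)/2$, then $D[f]=0$ and
\begin{equation*}
b[f]\ =\ \frac12\sum_{i<j}(f_i-f_j)^2-\kappa\sum_if_i^2\ \le\ -\frac14\sum_if_i^2 .
\end{equation*}
Hence $N[V]\ge n$, whatever $\eta$ and the values of $V$ outside $\Lambda$ are.

Let now $S_1,S_2,S_3\subseteq\Lambda$ be pairwise separated, and let $I_\alpha\doteq\{i\,|\,T_i\subseteq S_\alpha\}$. We number the sets so that $\#I_1\le\#I_2\le\#I_3$. We claim that $b[f]>0$ for every $f\neq0$ which is supported in $S_1$ and has $D[f]=0$.

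Such an $f$ takes a constant value $f_i$ on $T_i$, and $f_i=0$ for $i\notin I_1$. If all $f_i$ vanish, then $b[f]=2\sum_{i<j}f(e_{ij})^2>0$. Otherwise $\#I_3\ge\#I_1\ge1$. For $i\in I_1$ and $j\notin I_1$, the two edges at $e_{ij}$ contribute at least $f_i^2/2$. If $j\in I_2\cup I_3$, they contribute $f_i^2$, because then $e_{ij}\notin S_1$. Therefore
\begin{equation*}
b[f]\ \ge\ \Big(\frac{n-\#I_1}{2}+\frac{\#I_2+\#I_3}{2}-\kappa\Big)\sum_if_i^2\ \ge\ \frac14\sum_if_i^2\ >\ 0 .
\end{equation*}

Since $D\ge0$ and the dimension is finite, the claim implies that $\eta^{-1}D+b$ is positive definite on the functions supported in $S_1$ when $\eta$ is small. There are only finitely many triples. So we can fix $\eta$ and $\gamma>0$ such that every separated triple in $\Lambda$ has a member on which $q[u]\ge\gamma\,|u|_2^2$.

Finally, we set $V\doteq-2dM$ at the points outside $\Lambda$ which have a neighbor in $\Lambda$, and $V\doteq0$ at all remaining points. On each edge leaving $\Lambda$ we use the inequality $(s-t)^2+Mt^2\ge\frac{M}{M+1}s^2$. This gives, for all finitely supported $u$,
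\begin{equation*}
q[u]\ \ge\ q[u\mathbf 1_\Lambda]-\frac{2d}{M+1}\,|u\mathbf 1_\Lambda|_2^2 .
\end{equation*}
If $2d/(M+1)<\gamma$, then among any three separated subsets of $\Z^d$ one is not binding. Thus $P[V]\le2$. \epf

\appendix
\section{Appendix}

\subsection{Proof of Lemma \ref{lem-2.2}}\label{subsec-A.1}

Since the boundary of every hole lies in $L$, the fiber of $\widehat L$ over a point $z\in\R^2$ is $[0,|L^f|]$ if $z\in L$, it is $[|D|,|L^f|]$ if $z$ lies in the hole $D$, and it is empty if $z\notin L^f$.

(i) A polyhedron has finitely many holes, so $\widehat L$ is compact. Moving points upwards retracts $\widehat L$ onto $L^f\times\{|L^f|\}$. The set $L^f$ is a connected planar polyhedron with connected complement, and hence it is contractible.

(ii) The unbounded component of $\R^2\setminus L'$ is contained in that of $\R^2\setminus L$. Thus $L^f\subseteq L'^f$. Let $(z,h)\in\widehat L$, so that $z\in L'^f$ and $h\le|L'^f|$. If $z\in L'$, we are done. Otherwise $z$ lies in a hole $D'$ of $L'$ and in a hole $D$ of $L$. Then $D'\subseteq D$, and so $h\ge|D|\ge|D'|$.

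(iii) Being connected, each of the two sets lies in one component of the complement of the other. Suppose first that $L'$ lies in a hole $D$ of $L$. The set $\R^2\setminus D$ is connected, unbounded and disjoint from $L'$, so $L'^f\subseteq D$. As $L'^f$ is compact and $D$ is open, $|L'^f|<|D|$. Over $D$, the points of $\widehat{L'}$ have height at most $|L'^f|$, and those of $\widehat L$ have height at least $|D|$. So the lifts are disjoint. The case that $L$ lies in a hole of $L'$ is symmetric.

In the remaining case, $L^f$ is a connected set which avoids $L'$ and meets the unbounded component of $\R^2\setminus L'$. It is then contained in that component, and $L^f\cap L'^f=\varnothing$. \epf

\subsection{Proof of Lemma \ref{lem-2.3}}\label{subsec-A.2}

For a locally compact metrizable space $Y$, we write $\mathrm{hd}(Y)\le m$ if the cohomology with compact supports $H^i_c(Y;\mathbb F_2)$ vanishes for all $i>m$. For compact $Y$ these groups are the \v Cech groups. We use three standard facts; see \cite{Bre}.
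\begin{enumerate}
\item[(a)] If $Y'\subseteq Y$ is closed, $\mathrm{hd}(Y')\le m$ and $\mathrm{hd}(Y\setminus Y')\le m$, then $\mathrm{hd}(Y)\le m$. This follows from the long exact sequence.
\item[(b)] A proper surjection whose fibers are compact convex sets induces an isomorphism on $H_c^*$. This is the Vietoris--Begle theorem.
\item[(c)] A locally closed subset $Y\subseteq\R^m$ has $\mathrm{hd}(Y)\le m$.
\end{enumerate}

\noindent\textit{Step 1: The number of atoms.} For each $r$, the measures with at most $r$ atoms form a closed subset of $Z$. By (a), it suffices to show $\mathrm{hd}(Y_r)\le3k-3$ for $1\le r\le k$, where $Y_r\subseteq Z/\pm$ corresponds to the measures with exactly $r$ atoms.

Let $\widetilde Y_r$ be the space of tuples $(m_\alpha,z_\alpha,h_\alpha,s_\alpha)_{\alpha=1}^r$ such that
\begin{itemize}
\item $m_\alpha>0$ and $\sum_\alpha m_\alpha=1$;
\item the points $(z_\alpha,h_\alpha)\in Q$ are distinct, where $z_\alpha\in\R^2$ and $h_\alpha\in\R$;
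\item $s_\alpha\in\{+,-\}$, and points with opposite signs have distance at least $\varepsilon$ in the maximum norm.
\end{itemize}
Then $Y_r=\widetilde Y_r/G$, where the group $G=\mathfrak S_r\times\Z_2$ permutes the indices and reverses all signs.

\medskip\noindent\textit{Step 2: Decomposition into pieces.} Consider in $(\R^2)^r$ the hyperplanes on which one coordinate of some difference $z_\alpha-z_\beta$, $\alpha\ne\beta$, equals $0$, $\varepsilon$ or $-\varepsilon$. They partition $(\R^2)^r$ into finitely many relatively open convex faces. Let $\widetilde Y_{r,l}$ be the set of tuples for which $z=(z_\alpha)$ lies in a face of dimension exactly $l$. For every $l$ the union $\bigcup_{l'\le l}\widetilde Y_{r,l'}$ is closed and $G$--invariant. By (a), it suffices to bound $\mathrm{hd}(\widetilde Y_{r,l}/G)$.

Call two indices $\alpha\ne\beta$ \textit{linked} if $z_\alpha=z_\beta$, or if $s_\alpha\ne s_\beta$ and $|z_\alpha-z_\beta|_\infty<\varepsilon$. This relation depends only on the signs and on the face containing $z$. For linked indices we have $h_\alpha\neq h_\beta$. A \textit{piece} is a non-empty subset of $\widetilde Y_{r,l}$ obtained by fixing the face, the signs, and the order of $h_\alpha$ and $h_\beta$ for every linked pair. The pieces are open and closed in $\widetilde Y_{r,l}$, and $G$ permutes them.

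On a piece, the lexicographic order of the $r$ points $(z_\alpha,h_\alpha)$ is constant. An element of $G$ which maps a piece to itself therefore cannot permute the indices, and then it cannot reverse the signs either. Hence $\widetilde Y_{r,l}/G$ is homeomorphic to a finite disjoint union of pieces. It remains to show that $\mathrm{hd}(W)\le3k-3$ for every piece $W$.

\medskip\noindent\textit{Step 3: A single piece.} Let $F$ be the face belonging to $W$. The relation $z_\alpha=z_\beta$ divides the indices into $j\le r$ classes, and each class is ordered by height. Let $C$ be the compact convex set of all $(m,z,h)$ such that
\begin{itemize}
\item $m_\alpha\ge0$, $\sum_\alpha m_\alpha=1$ and $(z_\alpha,h_\alpha)\in Q$;
\item $z_\alpha=z_\beta$ for $\alpha,\beta$ in the same class;
\item $h_\beta-h_\alpha\ge\varepsilon$ for every linked pair with opposite signs and with $h_\alpha<h_\beta$ on $W$.
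\end{itemize}
Let $\Phi$ be the linear map which records
\begin{itemize}
\item the masses $m_1,\dots,m_{r-1}$;
\item the vectors $z_\alpha-z_1$, for one index $\alpha$ from each of the $j-1$ classes not containing the index $1$;
\item the $r-j$ differences $h_\beta-h_\alpha$ between consecutive members of a class.
\end{itemize}
It takes values in a Euclidean space of dimension
\begin{equation*}
(r-1)+2(j-1)+(r-j)\ =\ 2r+j-3\ \le\ 3k-3 .
\end{equation*}

A point of $C$ belongs to $W$ if and only if all masses are positive, $z\in F$, and the $r-j$ consecutive differences are positive. The condition $z\in F$ involves only the differences $z_\alpha-z_\beta$. On $C$, therefore, all these conditions are affine equations or strict affine inequalities for the value of $\Phi$. They define a locally closed set $T$ with $W=C\cap\Phi^{-1}(T)$.

The map $\Phi:W\to\Phi(C)\cap T$ is surjective, and it is proper because $C$ is compact. Its fibers are those of $\Phi|_C$, so they are compact and convex. By (b) and (c), $\mathrm{hd}(W)\le3k-3$. \epf

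\end{document}
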